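\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\crit}{\operatorname{crit}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\def\theenumi{\alph{enumi}}

\title{Optimal density estimation on arbitrary domains in nearly linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Spectral density estimators suit geographic data because a basis adapted to the study region can be computed once and reused. Their guarantees, however, depend on the regularity of the boundary and on uniform bounds for the basis. The Le Cam--Birg\'e theory needs neither. For any $M$-dimensional linear space and $N$ observations, it gives squared Hellinger risk of order $b+M/N$, where $b$ is the squared distance from the square root of the density to the space. Its estimators search nets of size exponential in $M$. We attain the same bound, with an absolute constant, in $O(NM\log^5(NM))$ operations, which is nearly the cost of reading the basis at the data. The result holds for every measure space, basis and density, and it extends to adversarial contamination and to model selection. A single concave likelihood with no tuning constant has the same statistical guarantee. We then determine the minimax Hellinger risk over spectral Sobolev classes of every order on every open set of finite volume. Up to constants independent of the domain and its dimension, this risk is an explicit function of the Neumann eigenvalues, and our estimator attains it adaptively up to an additive term of order $1/N$.
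\end{abstract}

\section{Introduction}\label{sec:intro}

A map of event intensity on an island, a lake or a watershed has to respect the shape of the region. It should be a probability density on that region, it should not smooth across barriers, and it should be cheap to recompute when the data change. One would also like to know that no other method is substantially more accurate. This last requirement is hard to verify. Coastlines are rough, regions contain narrow passages, and intensities are often sharply peaked in a few places and nearly zero elsewhere.

Our starting point is the projected diffusion kernel density estimator (PDKDE) of Nakagawa, Takanashi, McAlinn and Kanamori (2026). It stores $M$ Neumann eigenfunctions of the domain and averages them over the $N$ observations, at a cost of order $NM$. Those authors prove consistency for continuous densities on piecewise smooth domains, and a rate under a second-order spectral condition. The estimate can be negative, the constants depend on the domain, and the theorems do not cover the selected bandwidth or the finite-element basis used in practice.

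A much stronger guarantee is possible if computation is ignored. For any $M$-dimensional space $S$ of square-integrable functions, the testing method of Le Cam (1973) and Birg\'e (2006, 2007) gives an estimator with
\begin{equation}\label{eq:birge}
\E\big\|\sqrt{\hat f}-\sqrt f\big\|^2\le C\Big(\inf_{\psi\in S}\|\sqrt f-\psi\|^2+\frac MN\Big)
\qquad\text{for every density }f,
\end{equation}
where $C$ is absolute. Neither the geometry nor the size of $f$ enters the constant. The construction compares exponentially many candidates, and Birg\'e (2007, Section 1) identifies its computational cost as its main drawback. To our knowledge, no polynomial-time estimator satisfying \eqref{eq:birge} for general $S$ has been known.

We show that \eqref{eq:birge} can be attained at nearly the cost of PDKDE. Our \emph{reweighted root estimator} (RRE) also averages the basis functions over the sample. It uses weights that turn these averages into estimates of the coefficients of $\sqrt f$.

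The contributions are the following.
\begin{enumerate}
\item RRE satisfies \eqref{eq:birge} on every measure space and for every $S$, with exponential deviation bounds and under adversarial contamination. Its running time is nearly linear in $NM$ (Theorem~\ref{thm:main}).
\item The space can be chosen from the data within any finite list, with the oracle inequality of Birg\'e's model selection theorem (Theorem~\ref{thm:select}).
\item The bound \eqref{eq:birge} is also attained by maximizing one explicit concave likelihood (Theorem~\ref{thm:convex}).
\item On every open set of finite volume, the minimax risk for root densities of spectral smoothness $s$ and squared radius $L$ is of order
\[
\min\Big\{1,\ \inf_{M\ge1}\Big(\frac{M-1}{N}+\frac{L}{\lambda_{M+1}^{s}}\Big)\Big\},
\]
where $\lambda_m$ are the Neumann eigenvalues. The constants depend only on $s$ (Theorem~\ref{thm:minimax}).
\end{enumerate}
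Table~\ref{tab:compare} places the first result among existing methods.

\begin{table}[t]
\centering\small
\caption{Guarantees and costs for $N$ observations and $M$ precomputed basis functions.}\label{tab:compare}
\begin{tabular}{llll}
\hline
Method & Domain & Guarantee & Cost\\ \hline
PDKDE & Piecewise smooth & Asymptotic, in $L^2$ and pointwise & $O(NM)$\\
Compton and Li (2026) & Real line & Hellinger, up to logarithms & Nearly linear\\
T- and $\rho$-estimators & Arbitrary & Bound \eqref{eq:birge} & Exponential search\\
RRE & Arbitrary & Bound \eqref{eq:birge} & $O(NM\log^5(NM))$\\ \hline
\end{tabular}
\end{table}

Section~\ref{sec:related} discusses earlier work, and Section~\ref{sec:background} explains the obstacle to fast estimation of a root density. Section~\ref{sec:rre} develops the estimator. Section~\ref{sec:minimax} gives the minimax theorem, and Section~\ref{sec:discussion} discusses limitations. The proofs are in the appendices.

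\paragraph*{Notation}
We write $\|\cdot\|$ for the $L^2$ norm of a function and the operator norm of a matrix, $|\cdot|$ for the Euclidean norm, and $\ip\cdot\cdot$ for the inner product of functions or vectors. The order $\preceq$ is the positive semidefinite order, and $t_+=\max(t,0)$. The squared Hellinger distance is $h^2(f,f')=\|\sqrt f-\sqrt{f'}\|^2\le2$. The letter $C$ denotes absolute constants that may change between occurrences. Running times count real arithmetic operations, comparisons, square roots and Gaussian draws, given the values of the basis at the data.

\section{Related Work}\label{sec:related}

This paper connects three subjects: density estimation on complex domains, estimation under Hellinger loss, and fast robust statistics.

Diffusion smoothing (Botev, Grotowski and Kroese, 2010; Baddeley et al., 2022) and differential penalties (Ferraccioli et al., 2021) both follow the geometry of the support. PDKDE makes the first of these fast on a fixed domain. Minimax results for spectral estimators are available under volume doubling and Gaussian heat kernel bounds (Cleanthous et al., 2020). Bertin and Klutchnikoff (2026) develop a minimax theory on complex domains for estimation at a point. Our loss is global, and we assume nothing about the boundary or the heat kernel.

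Inequality \eqref{eq:birge}, as a statement of existence, belongs to the theory of T-estimators (Birg\'e, 2006, 2007) and $\rho$-estimators (Baraud, Birg\'e and Sart, 2017; Baraud and Birg\'e, 2018). Earlier bounds for sieve likelihood estimators involve the relation between the $L^2$ and supremum norms on the model (Barron, Birg\'e and Massart, 1999). Computable versions exist for structured models such as histograms and univariate piecewise polynomials (Baraud and Birg\'e, 2009; Sart, 2021). Compton and Li (2026) obtain nearly linear time and nearly optimal Hellinger risk for several univariate classes. These algorithms rely on a partition of the sample space, which a general basis does not provide.

Fitting the square root of a density goes back to Good and Gaskins (1971) and de Montricher, Tapia and Thompson (1975). Pinheiro and Vidakovic (1997) estimate its coefficients by weighting observations with a pilot estimate. Densities that are positive semidefinite quadratic forms in a basis were studied by Marteau-Ferey, Bach and Rudi (2020). Our concave likelihood outputs a density of that form, although its objective is different. Its analysis begins with the link between likelihood on a convex model and $\rho$-estimation found by Baraud and Birg\'e (2018).

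Several of our tools come from robust mean estimation. The balancing step adapts spectral filtering (Diakonikolas et al., 2016; Dong, Hopkins and Li, 2019), in the matrix-power form used by Jambulapati et al.\ (2021). Alternating reweighting with a descent step appears in Cheng, Diakonikolas and Ge (2019). Our deviation bounds use the Gaussian PAC-Bayesian method of Catoni and Giulini (2017). The new difficulty is that every vector to be averaged has an unknown length, and these lengths must be learned together with the mean.

\section{Background: Spectral Estimation of the Root Density}\label{sec:background}

Let $(D,\mu)$ be a $\sigma$-finite measure space, and let $X_1,\dots,X_N$ be independent with density $f$. The sample is \emph{$\eta$-contaminated} if an adversary inspects it and replaces at most $\eta N$ points by arbitrary points of $D$. The random draws of an algorithm are independent of the resulting sample.

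Let $S\subset L^2(\mu)$ have an orthonormal basis $u_1,\dots,u_M$ of real-valued measurable functions, and write $u=(u_1,\dots,u_M)^\top$. When these are Neumann eigenfunctions, PDKDE is
\[
\sum_{m=1}^M e^{-\lambda_mt/2}u_m(x)\,\frac1N\sum_{i=1}^Nu_m(X_i).
\]
Its variance involves $\int u_m^2f\,d\mu$, and so requires a bound on $u_m$ or on $f$. Under $L^2$ loss, some dependence of this kind is unavoidable (Birg\'e, 2007, Corollary 1).

The dependence disappears for the root density. Put
\[
\theta^*=\int u\sqrt f\,d\mu,\qquad b=b(S)=\inf_{\psi\in S}\|\sqrt f-\psi\|^2=1-|\theta^*|^2 .
\]
If $X$ has density $f$, the vector $y=u(X)/\sqrt{f(X)}$ satisfies
\begin{equation}\label{eq:moments}
\E y=\theta^*,\qquad \E yy^\top\preceq I,\qquad \E(\ip{\theta^*}{y}-1)^2\le b .
\end{equation}
The average of $N$ copies of $y$ would therefore estimate $\theta^*$ with mean squared error at most $M/N$, for every basis. But $f$ is unknown, so we observe only the direction of each copy.

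Replacing $\sqrt f$ by $\ip\theta u$ in this average gives the classical likelihood equation
\begin{equation}\label{eq:naive}
\theta=\frac1N\sum_{i=1}^N\frac{u(X_i)}{\ip{\theta}{u(X_i)}} .
\end{equation}
It has one solution for each attainable sign pattern of the denominators, and there can be exponentially many patterns. Requiring all denominators to be positive does not resolve the problem, because the projection $\ip{\theta^*}u$ can be negative at some of the observations.

\section{Reweighted Root Estimator}\label{sec:rre}

We repair \eqref{eq:naive} by adding a quadratic form to the squared denominators. Write $z_i=u(X_i)$. Terms with $z_i=0$ count as zero in the sums below. For $\theta\in\R^M$ and $\Lambda\succeq I/N$, define
\begin{equation}\label{eq:weights}
a_i(\theta,\Lambda)=\frac{z_i}{\sqrt{\ip{\theta}{z_i}_+^2+z_i^\top\Lambda z_i}} .
\end{equation}
The matrix $\Lambda$ must be large enough to give these vectors a bounded second moment. Its trace must also be small, so that few weights are changed appreciably.

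Fix a sufficiently large absolute integer $K$ and a failure probability $\beta\in(0,1)$. Put $\ell=\lceil\log_2(2NM/\beta)\rceil$.

\paragraph*{Balancing step}
Given $\theta$, start from $\Lambda=I/N$. For $\kappa=2^\ell K,\,2^{\ell-1}K,\dots,2K$ in turn, carry out the following stage.
\begin{enumerate}
\item Set $a_i=a_i(\theta,\Lambda)$ and $\Gamma=0$, and define
\[
H(\Gamma)=\frac1{\kappa N}\sum_{i=1}^N(1-a_i^\top\Gamma a_i)_+\,a_ia_i^\top .
\]
\item Repeat the following round $8\ell$ times. Draw an $M\times K\ell$ standard Gaussian matrix $G$ and put $B=H(\Gamma)^\ell GG^\top H(\Gamma)^\ell/(K\ell)$. Replace $\Gamma$ by $\Gamma+tB$, where $t\ge0$ is the smallest number such that $\tr\big(H(\Gamma+tB)B\big)\le\tr(B)/64$.
\item Replace $\Lambda$ by $\Lambda+3\Gamma$.
\end{enumerate}

\paragraph*{Estimator}
Start from $\theta=0$ and repeat $2K^2\ell$ times: compute $\Lambda$ by the balancing step, and update
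\begin{equation}\label{eq:update}
\theta\leftarrow(1-K^{-2})\,\theta+K^{-2}\,\frac1N\sum_{i=1}^Na_i(\theta,\Lambda).
\end{equation}
With $\hat\theta$ the final value, RRE is
\[
\hat\psi=\ip{\hat\theta}{u},\qquad \hat f=\hat\psi^2/\|\hat\psi\|^2 ,
\]
with $\hat f=u_1^2$ if $\hat\theta=0$. The estimate is nonnegative and integrates to one. Like PDKDE, it is stored as $M$ coefficients and evaluated at a point in $O(M)$ operations.

\subsection{Risk bound and running time}

The first result shows that the balancing step meets both requirements on $\Lambda$. It involves no statistical assumption.

\begin{lemma}[Balancing]\label{lem:balance}
For any $z_1,\dots,z_N$ and $\theta$, the balancing step can be implemented in $O(NM\ell^4)$ operations. With probability at least $1-8\ell^2(N+1)e^{-K\ell/16}$, its output satisfies
\begin{align}
\frac1N\sum_{i=1}^Na_i(\theta,\Lambda)a_i(\theta,\Lambda)^\top&\preceq KI,\label{eq:B1}\\
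\tr\Lambda&\le\frac MN+\frac{192}{KN}\sum_{i=1}^N\min\Big(1,\frac{z_i^\top\Lambda z_i}{\ip{\theta}{z_i}_+^2}\Big).\label{eq:B2}
\end{align}
Here a positive number divided by zero is $+\infty$.
\end{lemma}

See Appendix~\ref{app:balance} for the proof.

These two properties make \eqref{eq:update} contract towards $\theta^*$ from any starting point, until the statistical error is reached. This gives our main theorem.

\begin{theorem}[The Le Cam--Birg\'e bound in nearly linear time]\label{thm:main}
There are absolute constants $K$ and $A$ with the following property. For every $(D,\mu)$, $S$, $f$ and $N$, RRE uses $O(NM\ell^5)$ operations. For every $\eta$-contaminated sample and every $\xi\ge0$, with probability at least $1-e^{-\xi}-\beta$,
\[
\tfrac14h^2(\hat f,f)\le\|\hat\psi-\sqrt f\|^2\le A\Big(b(S)+\eta+\frac{M+\xi}{N}\Big).
\]
In particular, if $\eta=0$ and $\beta=1/(2N)$, then \eqref{eq:birge} holds.
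\end{theorem}

See Appendix~\ref{app:main} for the proof. The estimator does not use $b(S)$, $\eta$ or $\xi$.

\begin{remark}[Intensities]
Suppose that the points form a Poisson process with intensity $\nu f$, where $\nu>0$. Estimate the intensity by $N\hat f$, or by zero if $N=0$. Conditioning on $N$ and using $\E(\sqrt N-\sqrt\nu)^2\le1$ gives
\[
\E\big\|\sqrt{N\hat f}-\sqrt{\nu f}\big\|^2\le C\Big(\inf_{\psi\in S}\|\sqrt{\nu f}-\psi\|^2+M\Big).
\]
This is inequality (1.11) of Birg\'e (2007).
\end{remark}

\begin{remark}[Finite elements]
Theorem~\ref{thm:main} needs only orthonormality, so it applies directly to a numerical eigenbasis. Suppose that $S$ is spanned by the first $M$ Neumann eigenfunctions of a Galerkin space $\tilde V\subset H^1(D)$. Galerkin eigenvalues are at least the exact ones. Hence $b(S)\le2\|\sqrt f-v\|^2+2\|\nabla v\|^2/\lambda_{M+1}$ for every $v\in\tilde V$.
\end{remark}

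\subsection{Selection of the cutoff and the basis}

Let $S_1,\dots,S_J$ be spaces of dimensions $M_j\ge1$. Choose weights $\pi_j\ge0$ with $\sum_je^{-\pi_j}\le1$, and put $V_j=(M_j+\pi_j)/N$. Let $\hat\psi_{jk}$ be the output of RRE on $S_j+S_k$, with $\beta=1/(2NJ^2)$. In the manner of Goldenshluger and Lepski (2011), let $\hat\jmath$ minimize
\[
\crit(j)=AV_j+\max_k\big(\|\hat\psi_{jj}-\hat\psi_{jk}\|^2-2AV_k\big)_+ .
\]
Let $\tilde f$ be the density associated with $\hat\psi_{\hat\jmath\hat\jmath}$.

\begin{theorem}[Model selection]\label{thm:select}
For every $\eta$-contaminated sample and every $\xi\ge0$, with probability at least $1-e^{-\xi}-1/(2N)$,
\[
h^2(\tilde f,f)\le80A\min_j\Big(b(S_j)+\eta+\frac{M_j+\pi_j+\xi}{N}\Big).
\]
If $\eta=0$, then $\E h^2(\tilde f,f)\le C\min_j\{b(S_j)+V_j\}$.
\end{theorem}

See Appendix~\ref{app:select} for the proof.

To select a cutoff within one basis, take nested spaces of dimensions $1,2,4,\dots,M_{\max}$ and $\pi_j=M_j$. Each sum $S_j+S_k$ then belongs to the list, so one run per space suffices. The total cost is $O(NM_{\max}\ell^5)$, and adaptation loses no logarithm in the risk.

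\subsection{A concave likelihood without tuning constants}

The constant $K$ can be avoided at the price of solving a convex program. On the convex set
\[
\mathcal Q=\{(\theta,Q):\ Q\succeq\theta\theta^\top,\ \tr Q=1\},
\]
consider the concave function
\[
\mathcal L(\theta,Q)=\frac1N\sum_{i:\,z_i\ne0}\log\Big(\ip{\theta}{z_i}+\sqrt{z_i^\top Qz_i}\Big).
\]
The program has about $M^2/2$ variables, but its statistical cost is that of $M$ parameters.

\begin{theorem}[Lifted likelihood]\label{thm:convex}
Let $(\check\theta,\check Q)\in\mathcal Q$ satisfy $\mathcal L(\check\theta,\check Q)\ge\sup_{\mathcal Q}\mathcal L-\tau$, and put $\check f=u^\top\check Qu$. Then $\check f$ is a density. For every $\eta$-contaminated sample and every $\xi\ge0$, with probability at least $1-e^{-\xi}$,
\[
h^2(\check f,f)\le C\Big(b(S)+\eta+\frac{M+\xi}{N}+\tau\Big).
\]
\end{theorem}

See Appendix~\ref{app:convex} for the proof.

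\section{Application: minimax estimation on every domain}\label{sec:minimax}

Let $D\subset\R^d$ be any nonempty open set of finite volume, with Lebesgue measure. The Neumann Laplacian $-\Delta$ is the self-adjoint operator of the form $\int_D|\nabla v|^2$ on $H^1(D)$. Let $0=\lambda_1\le\lambda_2\le\cdots$ be its min--max values. These are its eigenvalues when the spectrum is discrete, but we do not assume discreteness.

Let $u_1$ be the positive constant of unit norm. Continue it to an orthonormal sequence with the eigenfunctions below the essential spectrum, in increasing order of eigenvalue. If there are only finitely many of these, continue arbitrarily. Let $\tilde f$ be the estimator of Theorem~\ref{thm:select} for this sequence and the dyadic cutoffs up to $N$.

For $s,L>0$, define
\[
\mathcal F_s(L)=\big\{f\text{ a density on }D:\ \|(-\Delta)^{s/2}\sqrt f\|^2\le L\big\},
\qquad
R_N=\inf_{\hat f}\sup_{f\in\mathcal F_s(L)}\E h^2(\hat f,f).
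\]
These classes impose no relation between values on opposite sides of a barrier. For $s=1$, the constraint says that the Fisher information $4\int_D|\nabla\sqrt f|^2$ is at most $4L$.

\begin{theorem}[Minimax risk on an arbitrary domain]\label{thm:minimax}
With the convention $L/0=\infty$, put
\[
r_N=\min\Big\{1,\ \inf_{M\ge1}\Big(\frac{M-1}{N}+\frac{L}{\lambda_{M+1}^s}\Big)\Big\}.
\]
There is $c_s>0$, depending only on $s$, such that for every $d$, $D$, $L$ and $N$,
\[
c_s\,r_N\le R_N\le C\,r_N .
\]
Moreover, $\sup_{f\in\mathcal F_s(L)}\E h^2(\tilde f,f)\le C(r_N+1/N)$ for all $s$ and $L$ simultaneously.
\end{theorem}

See Appendix~\ref{app:minimax} for the proof.

Without the computational claim, the upper bounds also follow from Birg\'e's theory. The lower bound cannot use the usual small perturbations of a constant density, since eigenfunctions may concentrate on tiny sets. We instead split a perturbation into its positive and negative parts and smooth both by heat flow.

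\begin{example}
Suppose that $\lambda_m\asymp m^{2/p}$ for large $m$. For fixed $s$ and $L$, we then have $R_N\asymp N^{-2s/(2s+p)}$. Bounded Lipschitz domains have $p=d$ by Weyl's law. For the planar horn $\{x_1>1,\ |x_2|<\exp(-x_1^\gamma)\}$ with $1<\gamma<2$, the number of eigenvalues below $\lambda$ is of order $\lambda^{\gamma/(2\gamma-2)}$ (Jak\v si\'c, Mol\v canov and Simon, 1992). Thus $p=\gamma/(\gamma-1)$, and a planar domain can have any effective dimension above two. The set $\{|x_2|<\exp(-|x_1|)\}$ has nonempty essential spectrum (Davies and Simon, 1992). There $R_N$ does not tend to zero, however large $s$ is.
\end{example}

\begin{example}
Large $s$ in $\mathcal F_s(L)$ entails Neumann boundary conditions, which the true density need not satisfy. Let $D$ be bounded. Add to the list the restrictions to $D$ of the dyadic trigonometric spaces on a cube containing $\overline D$ in its interior, and use weights $\pi_j=M_j+1$. If $\sqrt f$ is the restriction of a function in $H^s(\R^d)$, these spaces have $b=O(M^{-2s/d})$. The selected estimator then has risk $O(N^{-2s/(2s+d)})$, for every $s>0$ and every boundary. It also retains the guarantee of Theorem~\ref{thm:minimax}.
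\end{example}

\section{Discussion}\label{sec:discussion}

For linear models of the root density, the assumption-free Hellinger bound can be reached at nearly the cost of a projection estimator. With the Neumann basis, this gives a proper density whose risk is minimax on every domain of finite volume. The proof of Theorem~\ref{thm:minimax} uses only a symmetric contraction semigroup that preserves positivity and constants. It therefore also covers networks, manifolds and anisotropic media of finite measure.

The results have several limits. The constants $K$ and $A$ produced by the proof are large, and we report no numerical experiments. The lifted likelihood is probably the better starting point for software. Running times exclude the one-time construction of the basis. The selection rule is efficient for explicitly listed families, which excludes the family of all subsets of a large basis. Finally, Hellinger loss controls $L^1$ error, but it does not control pointwise error.

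\appendix
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\section{Error Analysis of the Reweighted Coefficients}

In both appendices, $C$ does not depend on $K$ until $K$ is fixed in Appendix~\ref{app:main}. Put
\[
\eps=b+\eta+\frac{M+\xi}{N}.
\]
Let $y_i=z_i/\sqrt{f(X_i)}$ for an unaltered observation, and $y_i=z_i$ for a replaced one. Formulas \eqref{eq:weights}, \eqref{eq:B1} and \eqref{eq:B2} are unchanged when each $z_i$ is multiplied by a positive number. We may therefore read them with $y_i$ in place of $z_i$.

We drop the index $i$ and write $P_N$ for the average over the sample. Define
\[
\alpha=\ip{\theta^*}{y}-1,\qquad T_R(t)=\max\{-R,\min(t,R)\}.
\]

\subsection{Uniform deviation bounds}

\begin{lemma}\label{lem:sample}
With probability at least $1-e^{-\xi}$, the following hold for all $\Gamma\succeq0$, $m\in\R^M$ and $R>0$:
\begin{align}
P_N\min(R^2,y^\top\Gamma y)&\le\tfrac32\tr\Gamma+CR^2\eps,\label{eq:R1}\\
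|P_NT_R(\ip my)-\ip m{\theta^*}|&\le C(|m|^2/R+R\eps),\label{eq:R2}\\
P_N\min(1,\alpha^2)&\le C\eps.\label{eq:R3}
\end{align}
\end{lemma}

\begin{proof}
By scaling, we may take $R=1$. Contamination changes each left side by at most $2\eta$, so we may also take $\eta=0$. Put $\xi'=\xi+\log3$, so that $(M+\xi')/N\le3\eps$.

Let $\Pi_0=\mathcal N(0,2I/N)$. Suppose that $\E\exp\phi(\ip\zeta y)\le\exp V(\zeta)$ for all $\zeta\in\R^M$. Then
\[
\int\exp\big\{NP_N\phi(\ip\zeta y)-NV(\zeta)\big\}\,d\Pi_0(\zeta)
\]
has expectation at most one. Apply Markov's inequality and the variational formula for relative entropy. With probability at least $1-e^{-\xi'}$, every Gaussian law $\Pi$ satisfies
\begin{equation}\label{eq:pac}
P_N\int\phi(\ip\zeta y)\,d\Pi(\zeta)\le\int V\,d\Pi+\frac{\mathrm{KL}(\Pi\,\|\,\Pi_0)+\xi'}{N}.
\end{equation}

For \eqref{eq:R1}, take $\phi(t)=\log(1+t^2)$. By \eqref{eq:moments} we may take $V(\zeta)=|\zeta|^2$. The law $\Pi=\mathcal N(0,2I/N+\Gamma/10)$ has relative entropy at most $N\tr\Gamma/40$. The right side of \eqref{eq:pac} is thus at most $\tr\Gamma/8+(2M+\xi')/N$. For a standard normal $Z$, the function $v\mapsto\E\log(1+vZ^2)$ is increasing. It is at least $v-3v^2/2\ge0.85v$ for $0\le v\le1/10$. The left side is therefore at least $0.085\,P_N\min(1,y^\top\Gamma y)$. Since $0.125/0.085<3/2$, this proves \eqref{eq:R1}.

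For \eqref{eq:R2}, take $\phi=\sin$. Since $\exp(\sin t)\le1+t+2t^2$, we may take $V(\zeta)=\ip\zeta{\theta^*}+2|\zeta|^2$. The law $\Pi=\mathcal N(m,2I/N)$ has relative entropy $N|m|^2/4$, and \eqref{eq:pac} gives
\[
P_N\big[e^{-|y|^2/N}\sin\ip my\big]\le\ip m{\theta^*}+C(|m|^2+\eps).
\]
The expression in brackets differs from $T_1(\ip my)$ by at most
\[
\min(1,|y|^2/N)+2\min(1,\ip my^2).
\]
Apply \eqref{eq:R1} with $\Gamma=I/N$ and with $\Gamma=mm^\top$. This proves one side of \eqref{eq:R2}, and replacing $m$ by $-m$ proves the other.

Finally, $\E\exp\min(1,\alpha^2)\le1+2\E\alpha^2\le e^{2b}$. Hence $P_N\min(1,\alpha^2)\le2b+\xi'/N$ with probability at least $1-e^{-\xi'}$. A union bound over the three events completes the proof.
\end{proof}

\subsection{Contraction of the update}

\begin{lemma}\label{lem:step}
Assume \eqref{eq:R1}--\eqref{eq:R3}, and let $K$ exceed a suitable absolute constant. Let $\theta\in\R^M$ be arbitrary, and let $\Lambda\succeq I/N$ satisfy \eqref{eq:B1} and \eqref{eq:B2}. Then the result $\theta'$ of \eqref{eq:update} satisfies
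\[
|\theta'-\theta^*|^2\le\Big(1-\frac1{2K^2}\Big)|\theta-\theta^*|^2+\frac{C\eps}{K}.
\]
\end{lemma}

\begin{proof}
Put $w=\theta^*-\theta$ and $\delta^2=|w|^2+\eps$. Define
\[
t=\ip wy,\qquad q=y^\top\Lambda y,\qquad r=\big((1+\alpha-t)_+^2+q\big)^{-1/2},
\]
with $r=0$ when $y=0$. Since $\ip\theta y=1+\alpha-t$, the average in \eqref{eq:update} is $v=P_N(ry)$.

\emph{Step 1: the trace of $\Lambda$.}
If $\ip\theta y<1/2$, then $|\alpha|>1/4$ or $|t|>1/4$. By \eqref{eq:R1} and \eqref{eq:R3}, this happens for a fraction at most $C\delta^2$ of the sample. At every other point, the summand in \eqref{eq:B2} is at most $4\min(1,q)$. Another use of \eqref{eq:R1} gives
\[
\tr\Lambda\le\eps+\frac{192}{K}\big(C\delta^2+6\tr\Lambda\big).
\]
For $K\ge2304$, it follows that $\tr\Lambda\le2\eps+C\delta^2/K$. Hence, with $\omega=\min(1,|\alpha|)+\min(1,q)$,
\begin{equation}\label{eq:omega}
P_N\min(1,q)+P_N\omega^2\le C(\eps+|w|^2/K).
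\end{equation}

\emph{Step 2: the direction of the update.}
Let $R=\sqrt K$. We claim that at every sample point
\begin{equation}\label{eq:pointwise}
rt\ge T_R(t)-2\omega|T_R(t)|-r|t|\,\mathbf 1\{|\alpha|>1/2\}.
\end{equation}
There are three cases.
\begin{itemize}
\item If $|\alpha|>1/2$, then $2\omega\ge1$, so the first two terms on the right have a nonpositive sum.
\item If $|\alpha|\le1/2$ and $t\ge0$, then $r\ge(1+|\alpha|+q)^{-1}\ge1-\omega$. Thus $rt\ge rT_R(t)\ge(1-\omega)T_R(t)$.
\item If $|\alpha|\le1/2$ and $t<0$, then
\[
r|t|\le\frac{|t|}{1+\alpha+|t|}\le(1+2|\alpha|)\min(1,|t|)\le(1+2\omega)|T_R(t)|.
\]
\end{itemize}
This proves \eqref{eq:pointwise}. We now average its three terms. By \eqref{eq:R2},
\[
P_NT_R(t)\ge\ip w{\theta^*}-C(|w|^2+K\eps)/\sqrt K .
\]
By \eqref{eq:R1}, $P_NT_R(t)^2\le C(|w|^2+K\eps)$. Together with \eqref{eq:omega} and the Cauchy--Schwarz inequality, this gives
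\[
P_N\,\omega|T_R(t)|\le C(|w|^2+K\eps)/\sqrt K .
\]
By \eqref{eq:B1}, $P_Nr^2t^2\le K|w|^2$. By \eqref{eq:R3}, the last term in \eqref{eq:pointwise} therefore has average at most $C\sqrt{K\eps}\,|w|\le|w|^2/4+CK\eps$ in absolute value. For $K$ large enough, we obtain $\ip{v-\theta^*}{w}\ge-|w|^2/2-CK\eps$. Equivalently,
\begin{equation}\label{eq:direction}
\ip{v-\theta}{w}\ge|w|^2/2-CK\eps .
\end{equation}

\emph{Step 3: the length of the update.}
Let $m$ be a unit vector, and write $T=T_{1/\delta}(\ip my)$. By \eqref{eq:R1} and \eqref{eq:R2},
\[
P_NT^2\le C,\qquad |P_NT-\ip m{\theta^*}|\le C\delta .
\]
Let $E$ be the set of sample points where $\max(|\alpha|,|t|,q)>1/4$ or $|\ip my|>1/\delta$. Outside $E$, we have $T=\ip my$ and $|r-1|\le C(|\alpha|+|t|+q)$. By \eqref{eq:R1}, \eqref{eq:R3} and \eqref{eq:omega},
\[
P_N\mathbf 1_E+P_N\mathbf 1_{E^c}(r-1)^2\le C\delta^2 .
\]
The Cauchy--Schwarz inequality and \eqref{eq:B1} now give
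\[
|\ip mv-P_NT|\le P_N\mathbf 1_E\,r|\ip my|+P_N\big(\mathbf 1_E+\mathbf 1_{E^c}|r-1|\big)|T|\le C\sqrt K\,\delta .
\]
Since $m$ is arbitrary, $|v-\theta^*|\le C\sqrt K\delta$. Hence $|v-\theta|^2\le CK\delta^2$.

\emph{Step 4: conclusion.}
We have $\theta^*-\theta'=w-K^{-2}(v-\theta)$. By \eqref{eq:direction} and Step 3,
\[
|\theta'-\theta^*|^2\le(1-K^{-2}+CK^{-3})|w|^2+C\eps/K .
\]
This is the asserted bound once $K$ is large enough.
\end{proof}

\section{Proofs}

\subsection{Proof of Lemma \ref{lem:balance}}\label{app:balance}

\emph{Cost.}
The function
\[
t\mapsto\tr\big(H(\Gamma+tB)B\big)=\frac1{\kappa N}\sum_i\big(1-a_i^\top\Gamma a_i-t\,a_i^\top Ba_i\big)_+\,a_i^\top Ba_i
\]
is continuous, piecewise linear, nonincreasing and eventually zero. The required $t$ therefore exists, and it is found by sorting at most $N$ breakpoints.

No $M\times M$ matrix has to be formed. We store only the numbers $z_i^\top\Lambda z_i$ and $a_i^\top\Gamma a_i$. One product of $H(\Gamma)$ with a vector costs $O(NM)$. Thus $H(\Gamma)^\ell G$, the numbers $a_i^\top Ba_i$ and $\tr B$ cost $O(NM\ell^2)$ per round. There are $8\ell^2$ rounds.

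\emph{The random event.}
Condition on the past at the start of a round, and write $H=H(\Gamma)$ and $p=2\ell$. Each $a_i^\top Ba_i$ equals $a_i^\top H^pa_i$ times a $\chi^2_{K\ell}/(K\ell)$ variable. Likewise, $\tr B$ equals $\tr H^p$ times a convex combination of such variables. By Chernoff's bound,
\begin{equation}\label{eq:sketch}
a_i^\top Ba_i\ge\tfrac12a_i^\top H^pa_i\quad\text{for all }i,\qquad \tr B\le2\tr H^p,
\end{equation}
except with probability at most $(N+1)e^{-K\ell/16}$. Assume from now on that \eqref{eq:sketch} holds in every round.

\emph{Proof of \eqref{eq:B1}.}
We show by induction that $N^{-1}\sum_ia_ia_i^\top\preceq\kappa I$ at the start of the stage with parameter $\kappa$. This holds for the first stage because $|a_i|^2\le N\le2^\ell K$.

Within a stage, $H$ decreases in the semidefinite order, starting from $H(0)\preceq I$. Let $\Psi=\tr H^{p+1}$. If $\|H\|>1/4$, then H\"older's inequality and $M\le2^\ell$ give
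\[
\tr H^p\le M^{1/(p+1)}\Psi^{p/(p+1)}\le2\Psi/\|H\|\le8\Psi .
\]
Let $H'\preceq H$ be the matrix after the round. If $m$ is a unit eigenvector of $H'$ with eigenvalue $\lambda$, Jensen's inequality gives $m^\top H^pm\ge(m^\top Hm)^p\ge\lambda^p$. Thus $\tr (H')^{p+1}\le\tr(H'H^p)$. Since $H'$ is a nonnegative combination of the matrices $a_ia_i^\top$, \eqref{eq:sketch} and the choice of $t$ yield
\[
\tr(H')^{p+1}\le2\tr(H'B)\le\frac{\tr B}{32}\le\frac{\tr H^p}{16}\le\frac\Psi2 .
\]
If $\|H\|>1/4$ after all $8\ell$ rounds, then $\Psi$ was halved in each round. This would give $2^{-4\ell-2}<\Psi\le M2^{-8\ell}\le2^{-7\ell}$, which is impossible. So the stage ends with $H(\Gamma)\preceq I/4$.

Put $\tau_i=a_i^\top\Gamma a_i$. The update of $\Lambda$ replaces $a_ia_i^\top$ by $a_ia_i^\top/(1+3\tau_i)$. For all $\tau\ge0$,
\[
\frac1{1+3\tau}\le(1-\tau)_++\frac14 .
\]
The new second moment is therefore at most $\kappa H(\Gamma)+\kappa I/4\preceq\kappa I/2$. This completes the induction, and the last stage gives \eqref{eq:B1}.

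\emph{Proof of \eqref{eq:B2}.}
Within a stage, let
\[
\Phi(\Gamma)=\frac1N\sum_i\int_0^{a_i^\top\Gamma a_i}(1-\tau)_+\,d\tau .
\]
The derivative of $\Phi(\Gamma+tB)$ in $t$ is $\kappa\tr(H(\Gamma+tB)B)$. It is at least $\kappa\tr(B)/64$ until the chosen value of $t$ is reached. Summing over the rounds gives
\[
\frac{\kappa}{64}\tr\Gamma\le\Phi(\Gamma)\le\frac1N\sum_i\min(1,\tau_i).
\]
The final output $\Lambda$ dominates the matrix $\Gamma$ of every stage. Hence $\tau_i\le z_i^\top\Lambda z_i/\ip\theta{z_i}_+^2$. Now $\Lambda$ is $I/N$ plus the sum of $3\Gamma$ over the stages, and the values of $1/\kappa$ sum to at most $1/K$. This proves \eqref{eq:B2}. \qed

\subsection{Proof of Theorem \ref{thm:main}}\label{app:main}

There are $2K^2\ell$ balancing steps, which gives the running time. Since $N+1\le2^\ell\beta$, the probability that any of them fails is at most $16K^2\ell^32^\ell e^{-K\ell/16}\beta$. Fix $K$ so that this is at most $\beta$ for all $\ell\ge1$, and so that Lemma~\ref{lem:step} applies.

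Suppose that no balancing step fails and that the event of Lemma~\ref{lem:sample} occurs. That event is uniform in $\Gamma$ and $m$, so Lemma~\ref{lem:step} applies to every iterate. Starting from $|0-\theta^*|\le1$, we obtain
\[
|\hat\theta-\theta^*|^2\le e^{-\ell}+CK\eps\le1/N+CK\eps .
\]
Since $\|\hat\psi-\sqrt f\|^2=b+|\hat\theta-\theta^*|^2$, the bound on $\hat\psi$ follows.

If $\hat\psi\ne0$, the nonnegativity of $\sqrt f$ gives
\[
h(\hat f,f)\le\Big\|\frac{\hat\psi}{\|\hat\psi\|}-\sqrt f\Big\|\le\big|1-\|\hat\psi\|\big|+\|\hat\psi-\sqrt f\|\le2\|\hat\psi-\sqrt f\| .
\]
If $\hat\psi=0$, the same conclusion is trivial. Finally, integrate the tail bound over the range $[0,2]$ of $h^2$. This gives $\E h^2(\hat f,f)\le C(b+\eta+M/N)+2\beta$. \qed

\subsection{Proof of Theorem \ref{thm:select}}\label{app:select}

Put $b_j=b(S_j)+\eta+\xi/N$. Apply Theorem~\ref{thm:main} to $S_j+S_k$, with $\xi+\pi_j+\pi_k$ in place of $\xi$. By a union bound, with the stated probability,
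\[
\|\hat\psi_{jk}-\sqrt f\|^2\le A\big(\min(b_j,b_k)+V_j+V_k\big)\qquad\text{for all }j,k .
\]
On this event, $\|\hat\psi_{jj}-\hat\psi_{jk}\|^2\le A(4b_j+6V_j+2V_k)$. Hence $\crit(j)\le7A(b_j+V_j)$ for every $j$. For any $k$,
\begin{align*}
\|\hat\psi_{\hat\jmath\hat\jmath}-\sqrt f\|^2
&\le2\|\hat\psi_{\hat\jmath\hat\jmath}-\hat\psi_{\hat\jmath k}\|^2+2\|\hat\psi_{\hat\jmath k}-\sqrt f\|^2\\
&\le2\big(\crit(\hat\jmath)-AV_{\hat\jmath}+2AV_k\big)+2A(b_k+V_{\hat\jmath}+V_k)\\
&\le2\crit(k)+6A(b_k+V_k)\le20A(b_k+V_k).
\end{align*}
Passing to the density costs a factor of four. Integrating the tail gives the bound in expectation. \qed

\subsection{Proof of Theorem \ref{thm:convex}}\label{app:convex}

The function $\check f$ is nonnegative and has integral $\tr\check Q=1$. Work on the event of Lemma~\ref{lem:sample}. Put
\[
w=\theta^*-\check\theta,\qquad \Lambda=\check Q-\check\theta\check\theta^\top,\qquad \sigma=|w|^2+\tr\Lambda .
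\]
Since $\tr\check Q=1=b+|\theta^*|^2$, we have
\begin{equation}\label{eq:sigma}
\sigma=b+2\ip w{\theta^*}.
\end{equation}
Pointwise, $(\sqrt{\check f}-\sqrt f)^2\le(\ip{\check\theta}u-\sqrt f)^2+u^\top\Lambda u$. Hence $h^2(\check f,f)\le b+\sigma$, and it suffices to bound $\sigma$.

At each sample point, define
\[
F=\tfrac12\Big(\ip{\check\theta}y+\sqrt{y^\top\check Qy}\Big),\qquad a=(1+\alpha)_+,\qquad \rho=\frac{F-a}{F+a},
\]
with $\rho=0$ if $y=0$. If $y\ne0$, then $F>0$, because $\mathcal L(0,I/M)$ is finite and hence so is $\mathcal L(\check\theta,\check Q)$.

The point $(\theta^*,\theta^*\theta^{*\top}+bI/M)$ belongs to $\mathcal Q$, and the corresponding value of $F$ is at least $a$. By concavity, the value at its midpoint with $(\check\theta,\check Q)$ is at least $(F+a)/2$. Comparing $\mathcal L$ at $(\check\theta,\check Q)$ and at this midpoint gives
\begin{equation}\label{eq:rho}
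-\tau\le P_N\log(1+\rho)\le P_N\rho .
\end{equation}

Let $t=\ip wy$ and $v=y^\top(\Lambda+ww^\top)y$. Suppose first that $|\alpha|\le1/20$. Then $\ip{\check\theta}y=a-t$ and
\[
\sqrt{y^\top\check Qy}\le\frac{a^2+y^\top\check Qy}{2a}=a-t+\frac v{2a}.
\]
It follows that
\[
\rho\le\frac{F-a}{2a}\le-\frac t{2a}+\frac v{8a^2}\le-\frac t2+|\alpha t|+\frac v7 .
\]
Consequently, for $R\ge5$, every sample point satisfies
\[
\rho\le-\tfrac12T_R(t)+\min(1,|\alpha|)\,|T_R(t)|+\tfrac17\min(R^2,v)+R\,\mathbf 1\{|\alpha|>1/20\}.
\]
Indeed, if $|\alpha|\le1/20$ and $v\le R^2$, then $|t|\le R$ and this is the preceding bound. In every other case the right side is at least one, while $\rho\le1$.

Average this inequality, and apply \eqref{eq:R1}--\eqref{eq:R3}, \eqref{eq:sigma} and \eqref{eq:rho}. The result is
\[
-\tau\le-\frac\sigma4+\frac{3\sigma}{14}+\frac{C\sigma}R+C\sqrt{\eps\sigma}+CR^2\eps .
\]
The first two terms sum to $-\sigma/28$. Taking $R$ to be a large absolute constant gives $\sigma\le C(\eps+\tau)$. \qed

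\subsection{Proof of Theorem \ref{thm:minimax}}\label{app:minimax}

\emph{Upper bounds.}
The span $S$ of $u_1,\dots,u_M$ contains the spectral subspace of $[0,\lambda_{M+1})$. Hence $b(S)\le L\lambda_{M+1}^{-s}$ on $\mathcal F_s(L)$. For $M\ge2$, apply Theorem~\ref{thm:main} and $M\le2(M-1)$. For $M=1$, the uniform density has loss $2-2\ip{\sqrt f}{u_1}\le2b(S)$. Since also $h^2\le2$, we get $R_N\le Cr_N$.

For $\tilde f$, round any $M\le N/2$ up to a power of two and apply Theorem~\ref{thm:select}. For $M>N/2$, the bound $h^2\le2\le4M/N$ suffices.

\emph{Lower bound.}
We show that for every $k\ge1$,
\begin{equation}\label{eq:lower}
R_N\ge c_s'\min\big\{1,\ k/N,\ L\lambda_{k+1}^{-s}\big\},
\end{equation}
where $c_s'>0$ depends only on $s$. To see that this suffices, let $M$ be the least positive integer with $L\lambda_{M+1}^{-s}\le M/N$. If there is none, take $k=N$ to get $R_N\ge c_s'$. Otherwise take $k=M$, and also $k=M-1$ if $M\ge2$. This gives
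\[
R_N\ge c_s'\min\Big\{1,\ \max\Big(\frac{L}{\lambda_{M+1}^{s}},\frac{M-1}N\Big)\Big\}\ge\frac{c_s'}{2}\,r_N .
\]

To prove \eqref{eq:lower}, fix $\lambda>\lambda_{k+1}$. The spectral subspace of $[0,\lambda]$ has dimension at least $k+1$. Choose in it orthonormal functions $v_1,\dots,v_k$ orthogonal to $u_1$. On any open set, the operator $P=\exp(\Delta/\lambda)$ is a contraction and preserves nonnegativity (Davies, 1989, Section 1.3). On the chosen spectral subspace it has an inverse of norm at most $e$.

For $\sigma\in\{-1,1\}^k$, define
\[
\phi_\sigma=\gamma\,P\Big[\Big(\sum_{j=1}^k\sigma_jP^{-1}v_j\Big)_+\Big],
\qquad
\gamma^2=\frac1{e^2}\min\Big\{\frac1{2k},\ \frac1{64N},\ \frac Lk\Big(\frac{2e}{s\lambda}\Big)^s\Big\}.
\]
These functions satisfy
\[
\phi_\sigma\ge0,\qquad \|\phi_\sigma\|^2\le e^2k\gamma^2\le\tfrac12,\qquad \phi_\sigma-\phi_{-\sigma}=\gamma\sum_j\sigma_jv_j .
\]
Since $\sup_{x\ge0}x^se^{-2x/\lambda}=(s\lambda/(2e))^s$, they also satisfy $\|(-\Delta)^{s/2}\phi_\sigma\|^2\le L$.

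Let $\phi_\sigma^\circ=\phi_\sigma-\ip{\phi_\sigma}{u_1}u_1$, and put
\[
g_\sigma=\phi_\sigma^\circ+\sqrt{1-\|\phi_\sigma^\circ\|^2}\;u_1 .
\]
This function has norm one. Because $\|\phi_\sigma\|\le1$, it equals $\phi_\sigma$ plus a nonnegative constant. Thus $g_\sigma\ge0$ and $f_\sigma=g_\sigma^2\in\mathcal F_s(L)$.

Suppose that $\sigma$ and $\sigma'$ differ in one coordinate. Taking positive parts is a contraction, so $\|\phi_\sigma-\phi_{\sigma'}\|\le2e\gamma$. The map $x\mapsto\sqrt{1-x^2}$ is $1$-Lipschitz on $[0,1/\sqrt2]$. Hence $h^2(f_\sigma,f_{\sigma'})\le8e^2\gamma^2$.

We apply Assouad's argument to an experiment with two samples. Let $\mathbb P_\sigma$ be the law of $N$ observations from $f_\sigma$ and $N$ independent observations from $f_{-\sigma}$. Squared Hellinger distance is subadditive over products. Neighboring laws therefore satisfy $h^2(\mathbb P_\sigma,\mathbb P_{\sigma'})\le16e^2N\gamma^2\le1/4$, and their total variation distance is at most $1/2$.

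Take any estimator with maximal risk $\bar R$ on $\mathcal F_s(L)$, and apply it to each sample. Let $W$ be the square root of the first estimate minus that of the second. Then
\[
\E_\sigma\|W-(g_\sigma-g_{-\sigma})\|^2\le4\bar R,\qquad \ip{g_\sigma-g_{-\sigma}}{v_j}=\gamma\sigma_j .
\]
Let $\hat\sigma_j\in\{-1,1\}$ be the sign of $\ip W{v_j}$, with ties broken arbitrarily. Bessel's inequality gives
\[
4\bar R\ge\gamma^2\sum_{j=1}^k\mathbb P_\sigma(\hat\sigma_j\ne\sigma_j).
\]
Averaged over $\sigma$, each probability is at least $1/4$ by the total variation bound. Hence $\bar R\ge k\gamma^2/16$. Letting $\lambda$ decrease to $\lambda_{k+1}$ proves \eqref{eq:lower}. \qed

\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Baddeley, A., Davies, T.\,M., Rakshit, S., Nair, G. and McSwiggan, G. (2022). Diffusion smoothing for spatial point patterns. \emph{Statist. Sci.} 37.

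Baraud, Y. and Birg\'e, L. (2009). Estimating the intensity of a random measure by histogram type estimators. \emph{Probab. Theory Related Fields} 143.

Baraud, Y. and Birg\'e, L. (2018). Rho-estimators revisited: general theory and applications. \emph{Ann. Statist.} 46.

Baraud, Y., Birg\'e, L. and Sart, M. (2017). A new method for estimation and model selection: $\rho$-estimation. \emph{Invent. Math.} 207.

Barron, A., Birg\'e, L. and Massart, P. (1999). Risk bounds for model selection via penalization. \emph{Probab. Theory Related Fields} 113.

Bertin, K. and Klutchnikoff, N. (2026). A minimax theory for pointwise density estimation on geometrically complex domains. arXiv:2611.38359.

Birg\'e, L. (2006). Model selection via testing: an alternative to (penalized) maximum likelihood estimators. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 42.

Birg\'e, L. (2007). Model selection for Poisson processes. \emph{IMS Lecture Notes Monogr. Ser.} 55. arXiv:math/0609549.

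Botev, Z.\,I., Grotowski, J.\,F. and Kroese, D.\,P. (2010). Kernel density estimation via diffusion. \emph{Ann. Statist.} 38.

Catoni, O. and Giulini, I. (2017). Dimension-free PAC-Bayesian bounds for matrices, vectors, and linear least squares regression. arXiv:1712.02747.

Cheng, Y., Diakonikolas, I. and Ge, R. (2019). High-dimensional robust mean estimation in nearly-linear time. \emph{SODA}.

Cleanthous, G., Georgiadis, A.\,G., Kerkyacharian, G., Petrushev, P. and Picard, D. (2020). Kernel and wavelet density estimators on manifolds and more general metric spaces. \emph{Bernoulli} 26.

Compton, S. and Li, J. (2026). Density estimation for Hellinger via minimum-distance estimators: mixtures of Gaussians, log-concave, and more. arXiv:2606.11469.

Davies, E.\,B. (1989). \emph{Heat Kernels and Spectral Theory}. Cambridge University Press.

Davies, E.\,B. and Simon, B. (1992). Spectral properties of Neumann Laplacian of horns. \emph{Geom. Funct. Anal.} 2.

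de Montricher, G.\,F., Tapia, R.\,A. and Thompson, J.\,R. (1975). Nonparametric maximum likelihood estimation of probability densities by penalty function methods. \emph{Ann. Statist.} 3.

Diakonikolas, I., Kamath, G., Kane, D., Li, J., Moitra, A. and Stewart, A. (2016). Robust estimators in high dimensions without the computational intractability. \emph{FOCS}.

Dong, Y., Hopkins, S.\,B. and Li, J. (2019). Quantum entropy scoring for fast robust mean estimation and improved outlier detection. \emph{NeurIPS}.

Ferraccioli, F., Arnone, E., Finos, L., Ramsay, J.\,O. and Sangalli, L.\,M. (2021). Nonparametric density estimation over complicated domains. \emph{J. R. Stat. Soc. Ser. B} 83.

Goldenshluger, A. and Lepski, O. (2011). Bandwidth selection in kernel density estimation: oracle inequalities and adaptive minimax optimality. \emph{Ann. Statist.} 39.

Good, I.\,J. and Gaskins, R.\,A. (1971). Nonparametric roughness penalties for probability densities. \emph{Biometrika} 58.

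Jak\v si\'c, V., Mol\v canov, S. and Simon, B. (1992). Eigenvalue asymptotics of the Neumann Laplacian of regions and manifolds with cusps. \emph{J. Funct. Anal.} 106.

Jambulapati, A., Li, J., Schramm, T. and Tian, K. (2021). Robust regression revisited: acceleration and improved estimation rates. arXiv:2106.11938.

Le Cam, L. (1973). Convergence of estimates under dimensionality restrictions. \emph{Ann. Statist.} 1.

Marteau-Ferey, U., Bach, F. and Rudi, A. (2020). Non-parametric models for non-negative functions. \emph{NeurIPS}.

Nakagawa, T., Takanashi, K., McAlinn, K. and Kanamori, T. (2026). Fast boundary-aware spatial intensity estimation on complex domains. arXiv:2607.22366.

Pinheiro, A. and Vidakovic, B. (1997). Estimating the square root of a density via compactly supported wavelets. \emph{Comput. Statist. Data Anal.} 25.

Sart, M. (2021). Estimating a density, a hazard rate, and a transition intensity via the $\rho$-estimation method. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 57.

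\endgroup
\end{document}
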